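# Energy profiles and borderline Onsager regularity for the 3D quasi-geostrophic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $0<\beta<1/3$ we characterize the energy profiles of $C^\beta$ weak solutions of the inviscid three-dimensional quasi-geostrophic equations. They are exactly the nonnegative functions of class $C^{2\beta/(1-\beta)}$. Every bounded nonnegative Lipschitz profile is attained by a solution with modulus of continuity $\theta^{1/3}\exp(B\sqrt{\log(1/\theta)})$. The solutions can be supported in an arbitrarily small ball.

## 1. Introduction

Let $\Omega=\mathbb T^2\times[0,2\pi]$. For a stream function $\Psi$ write
$$\nabla_h=(\partial_1,\partial_2),\qquad u=\nabla^\perp\Psi=(-\partial_2\Psi,\partial_1\Psi,0),\qquad \{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g .$$
The quasi-geostrophic system (QG) is
$$\mathcal E(\Psi):=\partial_t\Delta\Psi+\{\Psi,\Delta\Psi\}=0,$$
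with $\partial_3\Psi$ transported by $u$ on the two walls. Following Puel and Vasseur [PV], a function $\Psi$ with $\Psi,\nabla\Psi$ bounded and continuous is a *weak solution* if
$$\iint\nabla\Psi\cdot(\partial_t+u\cdot\nabla)\nabla\varphi\,dx\,dt=0\tag{1}$$
for all smooth $\varphi$ compactly supported in time. Test functions need not vanish at the walls. The *energy* is $\int_\Omega|\nabla\Psi(t)|^2dx$. All Hölder and Lipschitz classes below consist of bounded functions.

### Previous results

Novack [N2] proved that, for $\beta<1/5$, every smooth compactly supported $e\ge0$ is the energy of a weak solution with $\nabla\Psi\in C^\beta_{t,x}$. He proved energy conservation above $1/3$ in [N1], and conjectured in [N2] that $1/3$ is the threshold. Boutros, Markfelder and Titi [BMT] constructed nonunique admissible solutions in $L^\infty$.

Mean-zero solutions of the 2D Euler equations give solutions of QG that are independent of $x_3$. In this special class, each fixed $\beta<1/3$ is reached by Giri and Radu [GR] (see also [GS]). Du, Li and Ye [DLY] do the same with a prescribed smooth, strictly positive energy. For solutions that depend on $x_3$, I know of no improvement on $1/5$.

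The finest comparable results I know concern the 3D Euler equations.

* Isett [I3] constructed nonconservative solutions with modulus $\theta^{1/3}\exp\big(B\sqrt{\log(1/\theta)\log\log(1/\theta)}\big)$.
* De Rosa and Tione [DT], after Isett and Oh [IO], showed that strictly positive profiles in $C^{2\beta/(1-\beta)+\varepsilon}$ are attained by $C^\beta$ solutions.

### New results

Let $C_*$ be the class of bounded functions of $(t,x)$ whose increments over space-time distance $\theta\le1$ are at most
$$C\,\theta^{1/3}\exp\big(B\sqrt{\log(1/\theta)}\big).$$
Here $B$ is an absolute constant fixed in Section 4. Note that $C_*\subset\bigcap_{\beta<1/3}C^\beta$.

**Theorem 1.** *Let $e:\mathbb R\to[0,\infty)$.*

**(a)** *Let $0<\beta<1/3$. There is a weak solution with energy $e$ and $\nabla\Psi\in C^\beta(\mathbb R\times\Omega)$ if and only if $e\in C^{2\beta/(1-\beta)}(\mathbb R)$.*

**(b)** *If $e$ is Lipschitz, there is a weak solution with energy $e$ and $\nabla\Psi\in C_*$.*

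**(c)** *In both cases the solution can be supported in $\mathbb R\times U$, for any given nonempty open set $U$ in the interior $\Omega^\circ$. If $e\not\equiv0$ on an open interval $J$, there are uncountably many such solutions that coincide for $t\notin J$.*

**Theorem 2.** **(a)** *Let $\Psi_0$ be a smooth solution on $[0,T]\times\Omega$, let $U\subset\Omega^\circ$ be nonempty and open, and let $e\ge0$ be Lipschitz with compact support in $(0,T)$. There is a weak solution with $\nabla\Psi\in C_*$ whose energy exceeds that of $\Psi_0$ by exactly $e$. It equals $\Psi_0$ outside $U$ and for $t$ near $0$ and $T$.*

**(b)** *Let $\Psi_0\in C_c^\infty(\mathbb R\times\Omega^\circ)$ have zero mean on every horizontal torus. Then $\Psi_0$ is a uniform limit of weak solutions whose gradients lie in $C_*$ and converge weakly-$*$ in $L^\infty$ to $\nabla\Psi_0$.*

Theorem 1 proves Novack's conjecture with compactly supported, hence fully three-dimensional, solutions. It also goes beyond what the 2D Euler results give. Part (a) has no loss in either exponent and allows the energy to vanish. Part (b) gives a single solution in all classes below $1/3$, without the $\log\log$ factor of the Euler result. With $e$ positive and either constant or strictly decreasing, part (c) gives nonuniqueness among conservative solutions and among dissipative ones.

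The exact endpoint $C^{1/3}$ is not reached here, and nothing is claimed for the Euler equations.

### Method

Since $u_3=0$, waves placed in disjoint thin horizontal layers stay disjoint under the flow. They play the role of the Mikado flows of [DS], and no gluing is needed. We use Novack's observation [N2] that functions of $x_3$ factor out of the nonlinearity.

The price is that the waves produce a stress that oscillates in $x_3$. The horizontal part of this oscillation is harmless, but the vertical part is as large as the error being corrected. The main new step, Lemma 8, removes it. We let the layers travel vertically, modulate the vertical wavenumber inside each layer, and add an explicit corrector.

Every operation is local, so each step loses only an absolute constant. Temporal correctors were used in [BV, GR], and travelling profiles with disjoint supports in [DLY]. Mollification along the flow and the form of the iteration lemma come from [I1]. The optimization of the frequencies follows [I3].

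## 2. The necessary condition

We adapt the argument of [CET, I2].

**Proposition 3.** *Let $0<\beta<1$. Suppose $\Psi$ is a weak solution and $\nabla\Psi$ is $C^\beta$ in $(x_1,x_2)$, uniformly in $(t,x_3)$. Then its energy satisfies $|e(t)-e(t')|\le C|t-t'|^{2\beta/(1-\beta)}$. In particular $e$ is constant if $\beta>1/3$.*

*Proof.* Let $v=\nabla\Psi$, and let a subscript $\varepsilon$ denote horizontal mollification with an even kernel. Let $\mathbb P$ be the orthogonal projection of $L^2(\Omega)$ onto the closure of the smooth gradients. Testing (1) with $\varphi_\varepsilon$ gives $\partial_tv_\varepsilon=-\mathbb P\sum_{k\le2}\partial_k(u_kv)_\varepsilon$, and $\mathbb Pv_\varepsilon=v_\varepsilon$. Hence $v_\varepsilon\in C^1_tL^2_x$ and
$$\frac d{dt}\int|v_\varepsilon|^2=2\sum_{k\le2}\int\big((u_kv)_\varepsilon-(u_k)_\varepsilon v_\varepsilon\big)\cdot\partial_kv_\varepsilon=O(\varepsilon^{3\beta-1}).$$
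Also $e-\int|v_\varepsilon|^2=\int\big((|v|^2)_\varepsilon-|v_\varepsilon|^2\big)=O(\varepsilon^{2\beta})$. Take $\varepsilon=|t-t'|^{1/(1-\beta)}$. ∎

## 3. Stresses and the iteration lemma

We work on $\mathbb X=\mathbb T^2\times\mathbb R$. We write $K^a$ for the closed $a$-neighbourhood of a set $K$.

### 3.1. Identities

A *stress* is a field of $3\times2$ matrices $R$ with $R_{12}=R_{21}$. Symmetric $2\times2$ matrices are regarded as stresses with zero third row. Define
$$\mathcal DR=\sum_{i=1}^3\partial_i(\partial_2R_{i1}-\partial_1R_{i2}),\qquad \mathcal B(f)=\tfrac12\big(\nabla f\otimes\nabla_hf-f\,\nabla\nabla_hf\big).$$
For $Y=(Y_1,Y_2)$ put $\operatorname{rot}Y=\partial_2Y_1-\partial_1Y_2$ and $(\mathcal SY)_{ik}=\partial_iY_k+\partial_kY_i$, where $Y_3=0$. Directly from the definitions,
$$\mathcal D(f\,\mathrm{Id})=\mathcal D(\nabla\nabla_hf)=0,\qquad \mathcal D\mathcal SY=\Delta\operatorname{rot}Y,\qquad\{f,g\}=\operatorname{rot}(g\nabla_hf).$$
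In particular $\mathcal D(\nabla f\otimes\nabla_hg)=\sum_i\partial_i\{g,\partial_if\}$ and $\mathcal D(g\nabla\nabla_hf)=\sum_i\partial_i\{\partial_if,g\}$. Expanding these, and using $\mathcal D(\nabla\nabla_hf^2)=0$, we obtain
$$\Delta\{f,g\}=\mathcal D\mathcal S(g\nabla_hf),\tag{2}$$
$$\{f,\Delta f\}=\mathcal D(\nabla f\otimes\nabla_hf)=\mathcal D\mathcal B(f),\tag{3}$$
$$\{f,\Delta g\}+\{g,\Delta f\}=\Delta\{f,g\}-2\mathcal D(g\nabla\nabla_hf).\tag{4}$$
If a stress $A$ has zero third row, then $\mathcal D(\partial_3A)=\mathcal D(e_3\otimes\operatorname{div}_hA)$. Applying this to $HA$, with $H=H(t,x_3)$, gives
$$\mathcal D\big((\partial_3H)A\big)=\mathcal D\big(H\,(e_3\otimes\operatorname{div}_hA-\partial_3A)\big).\tag{5}$$
By (3), $\mathcal E(\Psi)$ is a distribution whenever $\nabla\Psi$ is continuous. Its action on $\varphi$ is the integral in (1), taken over $\mathbb R\times\mathbb X$.

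### 3.2. The iteration lemma

Fix a nonempty bounded open set $U\subset\mathbb X$, a smooth function $\Psi_0$, and a continuous function $g_0(t)$. For a given $\Psi$ define the added energy and the energy gap by
$$h(t)=\big\langle|\nabla\Psi|^2-|\nabla\Psi_0|^2\big\rangle,\qquad g=g_0-h,\qquad\text{where }\langle f\rangle=\frac1{|U|}\int_Uf\,dx .$$
Let $D=\partial_t+u\cdot\nabla$. The absolute constants $\varepsilon_0\le1\le M$ will be chosen in Section 5.5.

Let $\delta,\tau>0$ and $\ell=\tau\delta^{1/2}$. A *state at level $(\delta,\tau)$* consists of a smooth function $\Psi$ and a smooth stress $R$ on $\mathbb R\times\mathbb X$, a closed set $\Sigma\subset\mathbb R$, and a compact set $K\subset U$ with $|K|\ge|U|/2$, such that:

* **(S1)** $\Psi-\Psi_0$ and $R$ are supported in $\Sigma\times K$.
* **(S2)** $\tau\ell^k|\nabla^{k+2}\Psi|\le\varepsilon_0$ for $k=0,1,2$, and $\tau^2|D\nabla^2\Psi|\le1$.
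* **(S3)** $\ell^k|\nabla^kR|\le\delta$ for $k=0,1,2$, and $\tau|DR|\le\delta$.
* **(S4)** $0\le g\le5M\delta$ and $\tau|h'|\le\delta$ on $\mathbb R$, and $g\ge M\delta$ on $\Sigma$.

**Lemma 4.** *There are absolute constants $C_0\ge1$ and $N_0>16C_0^2$ with the following property. Let $(\Psi,R,\Sigma,K)$ be a state at level $(\delta,\tau)$. Let $\Gamma\ge N_0$, $n\ge N_0\Gamma$ and $V\ge\delta^{1/2}+\|\nabla\Psi\|_\infty$. Assume*
$$\ell\le1,\qquad K_+:=K^{7V\tau}\subset U,\qquad |g_0(t)-g_0(t')|\le\delta/n\ \text{ for }|t-t'|\le\tau.\tag{6}$$
*Then there is a state $(\Psi_+,R_+,\Sigma_+,K_+)$ at level*
$$\delta_+=\frac{\Gamma\delta}n,\qquad\tau_+=\frac\tau{\Gamma n},$$
*with $\mathcal E(\Psi_+)+\mathcal DR_+=\mathcal E(\Psi)+\mathcal DR$ and $\Sigma_+\subset(\Sigma\cup\operatorname{supp}g_0)^{7\tau}$. The increment $\psi=\Psi_+-\Psi$ satisfies*
$$|\psi|\le C_0\delta\tau,\qquad|\nabla\psi|\le C_0\delta^{1/2},\qquad|\nabla^2\psi|+V^{-1}|\partial_t\nabla\psi|\le C_0n/\tau.\tag{7}$$
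*The construction has two further properties.*

*(i) With all other data fixed, $(\Psi_+,R_+,\Sigma_+)$ at time $t$ depends only on $(\Psi,R,\Sigma)$ in $[t-10\tau,t+10\tau]$.*

*(ii) Given $t_*\in\Sigma$, there is a second output with all the same properties. It agrees with the first for $|t-t_*|\ge2\tau$, and at time $t_*$ the two gradients differ by at least $(\delta|U|)^{1/2}$ in $L^2$.*

## 4. Proof of the theorems

**Proposition 5.** *Let $\Psi_0$ and a stress $R_0$ belong to $C_c^\infty(\mathbb R\times\mathbb X)$, with $\operatorname{supp}R_0\subset\Sigma_0\times U$ and $\Sigma_0$ closed. Let $g_0\in C^{0,\alpha}(\mathbb R)$ with $0<\alpha\le1$. Suppose that for some $\delta_0>0$,*
$$|R_0|\le\delta_0,\qquad0\le g_0\le5M\delta_0,\qquad g_0\ge M\delta_0\ \text{ on }\Sigma_0 .$$
*Then for every $\varepsilon>0$ there is $\Psi$ such that:*

* *$\mathcal E(\Psi)=\mathcal E(\Psi_0)+\mathcal DR_0$ and $h=g_0$;*
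* *$|\Psi-\Psi_0|\le\varepsilon$, and $\|\nabla\Psi\|_\infty$ is bounded independently of $\varepsilon$;*
* *$\Psi-\Psi_0$ is supported in $(\operatorname{supp}g_0)^\varepsilon\times K$ for a compact $K\subset U$;*
* *$\nabla\Psi\in C^{\alpha/(2+\alpha)}$ if $\alpha<1$, and $\nabla\Psi\in C_*$ if $\alpha=1$.*

*If $g_0\not\equiv0$ on an open interval $J$, there are uncountably many such $\Psi$ that coincide for $t\notin J$.*

*Proof.* **Parameters.** Set $\delta_{q+1}=\Gamma\delta_q/n_q$ and $\tau_{q+1}=\tau_q/(\Gamma n_q)$, with the following choices.

If $\alpha<1$, take $n_q=\Gamma^{(1+\alpha)/(1-\alpha)}$, where $\Gamma\ge N_0$ is so large that $n_q\ge N_0\Gamma$. Then
$$\delta_q/\delta_0=(\tau_q/\tau_0)^\alpha.\tag{8}$$
If $\alpha=1$, take $\Gamma=N_0$ and $n_q=2^qN_0^2$. Then
$$\delta_q/\tau_q=N_0^{2q}\,\delta_0/\tau_0,\qquad\delta_q\le2^{-q^2/2}\delta_0.\tag{9}$$
Put $V=\|\nabla\Psi_0\|_\infty+(C_0+1)\sum_q\delta_q^{1/2}$, which does not depend on $\tau_0$. Choose a compact $K_0\subset U$ that contains the spatial support of $R_0$ and has $|K_0|\ge|U|/2$.

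For small $\tau_0$, the data $(\Psi_0,R_0,\Sigma_0,K_0)$ form a state at level $(\delta_0,\tau_0)$. Since $\sum\tau_q\le2\tau_0$, the first two conditions in (6) hold at every step if $\tau_0$ is small. The third follows from $[g_0]_\alpha\tau_q^\alpha\le\delta_q/n_q$. By (8) or (9), this holds for all $q$ once it holds for $q=0$, which is again true for small $\tau_0$.

**The limit.** Lemma 4 now gives states $(\Psi_q,R_q,\Sigma_q,K_q)$ for all $q$. By (7), $\Psi_q$ and $\nabla\Psi_q$ converge uniformly. The stresses and the gaps tend to zero uniformly. This proves the first three assertions if $\tau_0$ is small.

**Regularity.** By (7), the increments of $\nabla\Psi-\nabla\Psi_0$ over distance $\theta\le1$ are at most
$$C\sum_q\min\big(\delta_q^{1/2},\ \theta\,n_q/\tau_q\big).$$
If $\alpha<1$, this is at most $C\sum_q\min(\tau_q^{\alpha/2},\theta/\tau_q)\le C\theta^{\alpha/(2+\alpha)}$, because $\tau_q$ is a geometric sequence.

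If $\alpha=1$, split the sum at $q_*=2\sqrt{\log(1/\theta)}$. By (9), the terms with $q\ge q_*$ contribute at most $C2^{-q_*^2/4}\le C\theta^{1/3}$. For the other terms use
$$\min\big(\delta_q^{1/2},\theta n_q/\tau_q\big)\le(\theta\,\delta_qn_q/\tau_q)^{1/3}=C\theta^{1/3}(2N_0^2)^{q/3}.$$
Summing over $q<q_*$ gives $\nabla\Psi\in C_*$ with $B=\frac23\log(2N_0^2)$.

**Multiplicity.** Take $t_*\in J$ with $g_0(t_*)>0$. Choose $q_0$ with $5M\delta_{q_0}<g_0(t_*)$ and $10\sum_{q\ge q_0}\tau_q<\operatorname{dist}(t_*,\mathbb R\setminus J)$. By (S1) and (S4), $t_*\in\Sigma_q$ for all $q\ge q_0$. At each such step we may therefore choose either output in (ii).

By (i) and (ii), all the resulting limits agree outside $J$. If two sequences of choices first differ at step $q$, then the $L^2$ distance between the limiting gradients at time $t_*$ is at least
$$|U|^{1/2}\Big(\delta_q^{1/2}-2C_0\sum_{p>q}\delta_p^{1/2}\Big)\ge(\delta_q|U|)^{1/2}\big(1-4C_0N_0^{-1/2}\big)>0.$$
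So distinct sequences of choices give distinct limits. ∎

**Proof of Theorem 1.** Necessity in (a) is Proposition 3. For the rest, apply Proposition 5 with $\Psi_0=0$, $R_0=0$, $\Sigma_0=\emptyset$, $g_0=e/|U|$ and $\delta_0$ large. If $\alpha=2\beta/(1-\beta)$, then $\alpha/(2+\alpha)=\beta$. Test functions on $\Omega$ extend to $\mathbb X$, and $\Psi$ vanishes outside $U$, so (1) holds. ∎

**Proof of Theorem 2.** For (a), extend $\Psi_0$ to a function in $C_c^\infty(\mathbb R\times\mathbb X)$. Apply Proposition 5 with $R_0=0$, $\Sigma_0=\emptyset$, $g_0=e/|U|$ and $\varepsilon$ small. We have $\mathcal E(\Psi)=\mathcal E(\Psi_0)$, and $\Psi=\Psi_0$ outside $U$. Hence the integral (1) over $(0,T)\times\Omega$ is the same for $\Psi$ as for $\Psi_0$.

For (b), let $Y=(\partial_2,-\partial_1)\Delta_h^{-1}\partial_t\Psi_0$ and $R_0=-\mathcal SY-\nabla\Psi_0\otimes\nabla_h\Psi_0$. Then $\mathcal E(\Psi_0)+\mathcal DR_0=0$. Take $U=\Omega^\circ$, $\delta_0=1+\|R_0\|_\infty$, and $\Sigma_0$ the time support of $R_0$. Let $g_0$ be $M\delta_0$ times a cutoff equal to $1$ on $\Sigma_0$. Apply Proposition 5 and let $\varepsilon\to0$. ∎

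**Remark (the potential $Q$ of [N2]).** Extend a solution from Theorem 1(c) periodically in $x_3$, and let $v=\nabla\Psi\in C^\beta$. Then
$$\partial_tv+\operatorname{div}(v\otimes u)=\operatorname{curl}Q,\qquad Q=(-\Delta)^{-1}\operatorname{curl}\operatorname{div}(v\otimes u).$$
Since $\operatorname{curl}v=0$ and $\operatorname{div}u=0$, the formula for $Q$ is unchanged when constants are subtracted from $v$ and $u$. Subtracting their values at $x$ shows that the $k$-th Littlewood–Paley piece of $Q$ at $x$ is $O(2^{-2\beta k})$. Thus $Q\in L^\infty_tC^{2\beta}_x$, as in the theorem of [N2].

## 5. Proof of Lemma 4

### 5.1. Normalization and size classes

Substitute $\Psi=\delta\tau\tilde\Psi(t/\tau,x/\ell)$, and likewise for $\Psi_0$. Also substitute $R=\delta\tilde R(t/\tau,x/\ell)$, $g_0=\delta\tilde g_0(t/\tau)$ and $V=\delta^{1/2}\tilde V$. This multiplies $\mathcal E(\Psi)+\mathcal DR$ by a constant. We may therefore assume
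$$\delta=\tau=\ell=1,\qquad V\ge1,$$
with horizontal period $L\ge2\pi$. Let $\lambda\in[n,2n]$ be the least number with $\lambda L\in2\pi\mathbb Z$.

All constants $C,C_k$ below are independent of the state and of $\Gamma,n,N_0,V,L,U$. Until $M$ is chosen, they are also independent of $M$. The constant $N_0$ is chosen last.

Let $\varrho\ge0$ denote a standard mollifier on $\mathbb R$ or $\mathbb R^3$, supported in the open unit ball, with $\varrho(0)>0$. Let $\varrho_\lambda$ be its rescaling to length $1/\lambda$. Mollifying in space, put
$$\bar\Psi=\varrho_\lambda*\Psi,\qquad\bar u=\nabla^\perp\bar\Psi,\qquad\bar D=\partial_t+\bar u\cdot\nabla .$$
By (S2),
$$|\nabla^k\bar u|\le C_k\lambda^{(k-3)_+}\qquad(k\ge1).\tag{10}$$
By the Jacobi identity, $\bar D\{f,g\}=\{\bar Df,g\}+\{f,\bar Dg\}$.

Write $f=\mathcal O(A)$ if, for all $k\ge0$,
$$|\nabla^kf|+\lambda^{-1}|\nabla^k\bar Df|\le C_kA\lambda^k .$$
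The ordinary symbol $O(A)$ means only $|f|\le CA$. Call $f$ *slow* if
$$|\nabla^kf|+\lambda^{-1}|\nabla^k\bar Df|\le C_k\lambda^{(k-2)_+}\ \text{ for all }k\ge0,\qquad\text{and}\qquad\bar Df=\mathcal O(1).$$

Let $X_\sigma(t,x)$ be the position at time $t+\sigma$ of the $\bar u$-trajectory through $(t,x)$. Define $T_\sigma f(t,x)=f(t+\sigma,X_\sigma(t,x))$. Then
$$\partial_\sigma T_\sigma=\bar DT_\sigma=T_\sigma\bar D.\tag{11}$$

**Lemma 6.** *(a) We have $\mathcal O(A)\mathcal O(A')=\mathcal O(AA')$ and $\nabla\mathcal O(A)=\mathcal O(\lambda A)$. If $f$ is slow, then $f$, $\nabla f$, $\nabla^2f$ and $\bar Df$ are $\mathcal O(1)$.*

*(b) Sums and products of slow functions are slow. So are their compositions with fixed smooth functions, on compact subsets of the domain.*

*(c) For $|\sigma|\le4$ and $k\ge1$, we have $|\nabla X_\sigma-\mathrm{Id}|\le C\varepsilon_0$ and $|\nabla^kX_\sigma|\le C_k\lambda^{(k-3)_+}$. The operator $T_\sigma$ preserves each of the families of bounds $|\nabla^kf|\le C_k\lambda^k$ and $|\nabla^kf|\le C_k\lambda^{(k-2)_+}$. It also preserves slowness.*

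*Proof.* Part (a) follows from the Leibniz rule, (10) and $[\partial_i,\bar D]=\partial_i\bar u\cdot\nabla$. For the rest, note that if $k_1+\dots+k_m=k$ with all $k_i\ge1$, and $c\ge1$, then
$$(m-c)_++\sum_i(k_i-c)_+\le(k-c)_+ .$$
The bounds on $X_\sigma$ follow by differentiating the flow equation and using Gronwall's inequality and induction on $k$, with $c=3$. The remaining claims follow from the chain rule, with $c=2$, and (11). ∎

### 5.2. Mollification, phases and cutoffs

Let $\nu$ be a finite measure supported in $\{|y|\le1/\lambda\}$. Then
$$\bar D(\nu*f)(x)=\int\Big[(Df)(x-y)+\big(\bar u(x)-u(x-y)\big)\cdot\nabla f(x-y)\Big]d\nu(y).$$
Hence $|\bar D(\nu*f)|\le C\|\nu\|$ for $f=R$ and for $f=\nabla^2\Psi$. Take $\nu=\nabla^k\varrho_\lambda$ and commute $\nabla^k$ with $\bar D$. This shows that both $R_\lambda=\varrho_\lambda*R$ and $\nabla^2\bar\Psi$ satisfy
$$|\nabla^kf|\le C_k\lambda^{(k-2)_+},\qquad|\nabla^k\bar Df|\le C_k\lambda^k.\tag{12}$$
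In particular $\nabla^2\bar\Psi=\mathcal O(1)$.

Let $\Psi'=\Psi-\bar\Psi$. By the fundamental theorem of calculus, $\nabla\Psi'$ is a sum of convolutions of entries of $\nabla^2\Psi$ with measures as above, of mass $O(1/\lambda)$. Therefore
$$|\nabla\Psi'|+|\bar D\nabla\Psi'|\le C/\lambda,\qquad|\nabla^2\Psi'|+|\nabla^3\Psi'|\le C.\tag{13}$$

**The stress.** Put $\bar R=\int\varrho(\sigma)T_{\sigma/\lambda}R_\lambda\,d\sigma$. By (11),
$$\bar D\bar R=\int\varrho\,T_{\sigma/\lambda}\bar DR_\lambda\,d\sigma=-\lambda\int\varrho'\,T_{\sigma/\lambda}R_\lambda\,d\sigma,\qquad\bar D^2\bar R=-\lambda\int\varrho'\,T_{\sigma/\lambda}\bar DR_\lambda\,d\sigma .$$
So $\bar R$ is slow, by (12) and Lemma 6. Also $|R-R_\lambda|\le C/\lambda$ and $|\bar R-R_\lambda|\le\lambda^{-1}\|\bar DR_\lambda\|_\infty$. With (S3), this gives
$$|\nabla^k(R-\bar R)|\le C\lambda^{k-1}\quad(k\le2),\qquad|\bar D(R-\bar R)|\le C.\tag{14}$$
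The stress $\bar R$ is supported in $\Sigma^1\times K^V$. Write $\bar R=\bar R_h+e_3\otimes\bar F$, where $\bar R_h$ is the symmetric $2\times2$ block.

**Cutoffs.** Let $\eta_0=\varrho*\mathbf 1_{K^{5V}}$ and $\eta=\int\varrho(\sigma)T_\sigma\eta_0\,d\sigma$. Material derivatives of $\eta$ fall on $\varrho$, so $\eta$ is slow. Since $|\bar u|\le V$, we have $\eta=1$ on $K^{3V}$ and $\eta=0$ outside $K_+$.

Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\chi(t-j)^2=1$. Choose $\tilde\chi\in C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$. Put $\chi_j=\chi(\cdot-j)$. Put $\tilde\chi_j=\tilde\chi(\cdot-j)$ if $j\in\Sigma^2$, and $\tilde\chi_j=0$ otherwise. In the latter case $\chi_j\bar R=0$.

**Phases.** For $|t-j|\le4$, let $\Phi_j$ be the horizontal part of $X_{j-t}(t,x)$, lifted to $\mathbb R^2$. Then
$$\bar D\Phi_j=0,\qquad\{\Phi_j^1,\Phi_j^2\}=1,\qquad|\nabla_h\Phi_j-\mathrm{Id}|\le C\varepsilon_0 .$$
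Since $\bar D\nabla\Phi_j=-\nabla\Phi_j\nabla\bar u$, Lemma 6 and (12) show that $\nabla\Phi_j$ is slow. Fix
$$v_1=(1,0),\quad v_2=(0,1),\quad v_3=(1,0),\quad v_4=(1,2),\quad v_5=(1,-2),$$
and vectors $v_i'$ with $\det(v_i',v_i)=1$. For $I=(j,i)\in\mathbb Z\times\{1,\dots,5\}$ put
$$\xi_I=v_i\cdot\Phi_j,\qquad\zeta_I=v_i'\cdot\Phi_j,\qquad s_I=\lambda x_3-t-\frac{5j+i}{40}.$$
Then $\bar D\xi_I=\bar D\zeta_I=0$ and $\{\zeta_I,\xi_I\}=1$. Because $\bar u_3=0$, we also have $\bar Ds_I=-1$. The gradients of $\xi_I$ and $\zeta_I$ are horizontally periodic, and so is $\lambda\xi_I$ modulo $2\pi$.

Call $F(t,x,s)$ a *slow profile* if every $\partial_s^kF$ is slow, uniformly in $s$. When $I$ is understood, write $F^\sharp=F(t,x,s_I)$. The chain rule and Lemma 6 give
$$F^\sharp,\ \nabla_hF^\sharp,\ \nabla_h^2F^\sharp=\mathcal O(1),\qquad\partial_3F^\sharp=\lambda(\partial_sF)^\sharp+\mathcal O(1),\qquad\bar DF^\sharp=\big((\bar D-\partial_s)F\big)^\sharp=\mathcal O(1).\tag{15}$$

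### 5.3. Waves in travelling layers

Fix a smooth $1$-periodic function $\gamma$ with $0\le\gamma\le1$. We take it supported where $\operatorname{dist}(s,\mathbb Z)<1/80$, and equal to $1$ where $\operatorname{dist}(s,\mathbb Z)\le1/100$. Put
$$\mu=\int_0^1\gamma^2,\qquad\Xi_I=\mu\,\nabla_h\xi_I\otimes\nabla_h\xi_I,\qquad c_I=\operatorname{tr}\Xi_I+\int_0^1(\gamma')^2 .$$
Let $a_I$ be slow and supported in $(j-4,j+4)\times K_+$. Let $m_I$ be a $1$-periodic slow profile. Define
$$\omega_I(t,x,s)=\int_0^s\big(m_I(t,x,s')-\partial_3\xi_I(t,x)\big)ds'\qquad(|s|<1/4),$$
and extend it periodically. It is used only near $\operatorname{supp}\gamma$. The *wave with amplitude $a_I$ and vertical wavenumber $m_I$* is
$$w_I=\lambda^{-2}\{\zeta_I,W_I\},\qquad W_I=\sqrt2\,a_I\,\gamma(s_I)\sin\Theta_I,\qquad\Theta_I=\lambda\xi_I+\omega_I^\sharp .$$

Distinct waves have disjoint supports. If $|j-j'|\ge8$, they are separated in time. Otherwise $s_I-s_{I'}$ is at distance at least $1/40$ from $\mathbb Z$.

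We write $f\equiv f'$ if $f-f'=\mathcal DR'$ for a stress $R'=\mathcal O(1/\lambda)$. Each such $R'$ below is given by an explicit local formula. It is supported in the union of the supports of the amplitudes and corrector profiles involved.

**Lemma 7.** *We have $W_I=\mathcal O(1)$ and $w_I,\bar Dw_I=\mathcal O(1/\lambda)$. Moreover,*
$$\Delta\bar Dw_I\equiv0,\qquad\{w_I,\Delta w_I\}\equiv\mathcal D\Big(a_I^2\,\Xi_I+a_I^2(\gamma^2m_I)^\sharp\,e_3\otimes\nabla_h\xi_I\Big).$$
*If $m_I=0$, then $\langle|\nabla w_I|^2\rangle=\langle c_Ia_I^2\rangle+O(1/\lambda)$.*

*Proof.* Drop the index and let $N=(\nabla_h\xi,m^\sharp)\in\mathbb R^3$. By (15), $\nabla\Theta=\lambda N+\mathcal O(1)$ and $\bar D\Theta=\mathcal O(1)$. Hence $\sin\Theta$, $\cos\Theta$, $W$ and $\bar DW$ are $\mathcal O(1)$. Since $\bar Dw=\lambda^{-2}\{\zeta,\bar DW\}$, the size bounds follow. By (2),
$$\Delta\bar Dw=\mathcal D\mathcal S(\lambda^{-2}\bar DW\,\nabla_h\zeta)\equiv0 .$$

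Using $\{\zeta,\xi\}=1$ and then differentiating twice, we find
$$\begin{aligned}
w&=\sqrt2\,\lambda^{-1}a\gamma\cos\Theta+\mathcal O(\lambda^{-2}),\\
\nabla w&=\sqrt2\,a\,(\gamma'\cos\Theta\;e_3-\gamma\sin\Theta\;N)+\mathcal O(\lambda^{-1}),\\
\nabla\nabla_hw&=-\sqrt2\,\lambda a\,(\gamma'\sin\Theta\;e_3+\gamma\cos\Theta\;N)\otimes\nabla_h\xi+\mathcal O(1).
\end{aligned}$$
In $\mathcal B(w)$ the terms containing $\gamma'$ cancel, and the others add up to
$$\mathcal B(w)=a^2\gamma^2\,N\otimes\nabla_h\xi+\mathcal O(\lambda^{-1}).$$
Let $H$ be periodic with $H'=\gamma^2-\mu$. Apply (5) to the function $\lambda^{-1}H(s_I)$ and the slow stress $A=a^2\nabla_h\xi\otimes\nabla_h\xi$. This gives $\mathcal D((\gamma^2-\mu)A)\equiv0$. With (3), it proves the formula for $\{w,\Delta w\}$.

If $m=0$, then
$$|\nabla w|^2=a^2\big(\gamma^2|\nabla_h\xi|^2+\gamma'^2\big)+a^2\big(\gamma'^2-\gamma^2|\nabla_h\xi|^2\big)\cos2\Theta+O(1/\lambda).$$
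We have $\cos2\Theta=(2\lambda)^{-1}\{\zeta,\sin2\Theta\}+O(1/\lambda)$. A horizontal integration by parts therefore shows that the second term has average $O(1/\lambda)$. In the first term, an integration by parts in $x_3$ replaces $\gamma^2$ and $\gamma'^2$ by their means, with error $O(1/\lambda)$. ∎

### 5.4. The vertical part of the stress

The next lemma moves a vertical flux into a travelling layer, up to a term that a corrector can absorb.

**Lemma 8.** *Let $f$ be slow. There are $1$-periodic slow profiles $P,Z,G$ with*
$$Z=(\bar D-\partial_s)P,\qquad G=f+\partial_sZ,\qquad\gamma^2G=G.$$
*They vanish at every $(t,x)$ such that $T_\sigma f(t,x)=0$ for all $|\sigma|\le2$.*

*Proof.* Let $F_\sigma=\int_0^\sigma T_{\sigma'}f\,d\sigma'$. By (11), $\bar DF_\sigma=\partial_\sigma F_\sigma-f$. For $0\le s\le1$ put
$$b(s)=\int\varrho(s-\sigma)F_\sigma\,d\sigma,\qquad p(s)=\int_0^sb(s')\,ds'.$$
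All $s$-derivatives of $b$ fall on $\varrho$, so $b$ and $p$ are slow profiles. From $\bar Db=\partial_sb-f$ we get
$$(\bar D-\partial_s)p=-b(0)-sf .$$
Take $\kappa\in C_c^\infty(0,1)$ equal to $1$ on $[\frac1{100},\frac{99}{100}]$. Let $P=\kappa p$, extended periodically. Then
$$Z=-\kappa\,(b(0)+sf)-\kappa'p$$
is a slow profile. For $\frac1{100}<s<\frac{99}{100}$ we have $\partial_sZ=-f$, so $G=0$ there. For the remaining $s\in[0,1]$ we have $\gamma=1$. The last claim follows from the formulas. ∎

Let $\mathcal I_1$ be the set of indices with $i\in\{1,2\}$, and $\mathcal I_2$ the set with $i\in\{3,4,5\}$. For small $\varepsilon_0$, the identities
$$\chi_j^2\bar F=\sum_{i=1,2}f_{(j,i)}\nabla_h\xi_{(j,i)}$$
define slow functions $f_I$ for $I\in\mathcal I_1$. Let $P_I,Z_I,G_I$ be given by Lemma 8. They are supported in $[j-3,j+3]\times K^{3V}$, and they vanish unless $j\in\Sigma^2$. For $I\in\mathcal I_1$ choose
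$$a_I=\eta\tilde\chi_j,\qquad m_I=G_I .$$
Then $a_I^2\gamma^2m_I=G_I$. Define the corrector
$$\phi=-\lambda^{-1}\sum_{\mathcal I_1}\{\xi_I,P_I^\sharp\},\qquad\text{so that}\qquad\bar D\phi=-\lambda^{-1}\sum_{\mathcal I_1}\{\xi_I,Z_I^\sharp\}.$$
At each time these sums have a bounded number of terms. By (15),
$$\phi,\ \nabla_h\phi,\ \bar D\phi=\mathcal O(1/\lambda).\tag{16}$$
By (2) and (15),
$$\Delta\bar D\phi=-\sum_{\mathcal I_1}\mathcal D\mathcal S\big(\lambda^{-1}Z_I^\sharp\nabla_h\xi_I\big)\equiv-\sum_{\mathcal I_1}\mathcal D\big((\partial_sZ_I)^\sharp\,e_3\otimes\nabla_h\xi_I\big).$$
Since $G_I-\partial_sZ_I=f_I$, Lemma 7 gives
$$\Delta\bar D\phi+\sum_{\mathcal I_1}\{w_I,\Delta w_I\}\equiv\mathcal D\Big(e_3\otimes\bar F+\eta^2\sum_{\mathcal I_1}\tilde\chi_j^2\,\Xi_I\Big)=\mathcal D(\bar R-\eta^2S),\tag{17}$$
where
$$S=\bar R_h-\sum_{\mathcal I_1}\tilde\chi_j^2\,\Xi_I .$$
The matrix $S$ is slow and symmetric. Put $\psi_1=\phi+\sum_{\mathcal I_1}w_I$. Both $S$ and $\psi_1$ vanish for $t\notin\Sigma^6$.

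### 5.5. The horizontal part of the stress

The matrices $v_i\otimes v_i$, $i=3,4,5$, form a basis of the symmetric $2\times2$ matrices, and
$$\mathrm{Id}=\tfrac34v_3\otimes v_3+\tfrac18v_4\otimes v_4+\tfrac18v_5\otimes v_5 .$$
We can therefore fix $\varepsilon_0$ and $c_*\in(0,1/4]$ so small that the following holds. For each $j$, the three matrices $\Xi_{(j,i)}$, $i=3,4,5$, form a basis. The dual basis $L_I$ has slow coefficients, and
$$L_I(\mathrm{Id}+S')\ge1/10\qquad\text{whenever }|S'|\le c_* .$$

The remaining waves will produce the stress $\eta^2(r(t)^2\mathrm{Id}+S)$, where $r$ is chosen to give the right energy. Define
$$E_0(t)=\Big\langle\eta^2\sum_{\mathcal I_2}\chi_j^2c_IL_I(\mathrm{Id})\Big\rangle,\qquad E_1(t)=\Big\langle|\nabla\psi_1|^2+\eta^2\sum_{\mathcal I_2}\chi_j^2c_IL_I(S)\Big\rangle .$$
Since $c_I\ge\operatorname{tr}\Xi_I$ and $|K|\ge|U|/2$, we have $E_0\ge2\langle\eta^2\rangle\ge1$. For $f$ supported in $K_+$ we have $\frac d{dt}\langle f\rangle=\langle\bar Df\rangle$. Also $\bar D\nabla\psi_1=O(1)$, because $\psi_1$ and $\bar D\psi_1$ are $\mathcal O(1/\lambda)$. Hence $E_0$, $E_1$, $E_0'$ and $E_1'$ are $O(1)$.

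Mollifying $g_0$ in time at unit scale, put
$$y=\varrho*g_0-h-E_1 .$$
By (6), $|\varrho*g_0-g_0|\le1/n$ and $|(\varrho*g_0)'|\le C/n$. Together with (S1) and (S4), this gives a constant $C'$, independent of $M$, such that $E_0\le C'$ and
$$|y-(g-E_1)|\le\frac1n,\qquad|y'|\le C',\qquad y\ge M-C'\ \text{ on }\Sigma^7,\qquad|y'|\le\frac{C'}n\ \text{ off }\Sigma^6.\tag{18}$$
Enlarge $C'$ so that $|S|\le C'$ as well. **Now fix**
$$M=C'+2+C'\max(1,C'/c_*).$$
From here on, constants may depend on $M$. In particular $y\le C$.

Let $d=2M\Gamma/n$. Taking $N_0\ge2M$, we have $1/n\le d\le1$. Define
$$r_0=\frac{y-d}{\sqrt{yE_0}}\ \text{ where }y>d,\qquad r_0=0\ \text{ elsewhere},\qquad r=\varrho_\lambda*r_0,\qquad\Sigma_+=\operatorname{supp}r .$$
Where $y>d$ we have $|r_0'|\le C|y'|/\sqrt y+C$. This is bounded, by (18). Indeed, on $\Sigma^6$ we have $y\ge1$, and off $\Sigma^6$ we have $|y'|/\sqrt y\le C'n^{-1/2}$. So $r_0$ is bounded and Lipschitz with absolute constants. It follows that $r$ is slow and $|r-r_0|\le C/\lambda$.

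Where $y>d$,
$$y-E_0r_0^2=2d-d^2/y\in[d,2d].\tag{19}$$
By (18), (19) and the choice of $M$, we have $r_0^2\ge\max(1,C'/c_*)$ on $\Sigma^7$. The same bound then holds for $r^2$ on $\Sigma^6$. Also $y=0$ outside $\Sigma^6\cup(\operatorname{supp}g_0)^1$. Therefore
$$\Sigma^6\subset\Sigma_+\subset(\Sigma\cup\operatorname{supp}g_0)^7 .$$
Moreover $r^{-2}S$, extended by zero off $\Sigma^6$, is slow and bounded by $c_*$. For $I\in\mathcal I_2$ choose
$$a_I=\eta\,\chi_j\,r\,\sqrt{L_I(\mathrm{Id}+r^{-2}S)},\qquad m_I=0 .$$
These amplitudes are slow, and $\sum_{\mathcal I_2}a_I^2\Xi_I=\eta^2(r^2\mathrm{Id}+S)$. Put $\psi_2=\sum_{\mathcal I_2}w_I$. Since $\mathcal D(\eta^2r^2\mathrm{Id})=0$, Lemma 7 gives
$$\sum_{\mathcal I_2}\{w_I,\Delta w_I\}\equiv\mathcal D(\eta^2S),\qquad\big\langle|\nabla\psi_1|^2+|\nabla\psi_2|^2\big\rangle=E_1+E_0r^2+O(1/\lambda).\tag{20}$$

### 5.6. The new stress

Let $w=\sum_Iw_I$, $\psi=w+\phi=\psi_1+\psi_2$ and $\Psi_+=\Psi+\psi$. Then
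$$\psi,\ \bar D\psi=\mathcal O(1/\lambda).\tag{21}$$
Since $\partial_t=\bar D-\bar u\cdot\nabla$ and $|\bar u|\le V$, this proves (7) with an absolute constant $C_0$.

By (4) and the polarization of (3),
$$\mathcal E(\Psi_+)-\mathcal E(\Psi)=\Delta\bar D\psi-2\mathcal D(\psi\nabla\nabla_h\bar\Psi)+\mathcal DR_{\rm mol}+\{\psi,\Delta\psi\},$$
where $R_{\rm mol}=\nabla\Psi'\otimes\nabla_h\psi+\nabla\psi\otimes\nabla_h\Psi'$. The stress $\psi\nabla\nabla_h\bar\Psi$ is $\mathcal O(1/\lambda)$. By Lemma 7, $\Delta\bar D\psi\equiv\Delta\bar D\phi$.

The waves have disjoint supports, so (2)–(4) give
$$\{\psi,\Delta\psi\}=\sum_I\{w_I,\Delta w_I\}+\mathcal D\Big(\mathcal S(w\nabla_h\phi)-2w\nabla\nabla_h\phi+\nabla\phi\otimes\nabla_h\phi\Big).$$
The last stress is $\mathcal O(1/\lambda)$, by (16) and Lemma 7. Adding (17) and the first formula in (20), we conclude that
$$\mathcal E(\Psi_+)-\mathcal E(\Psi)=\mathcal D(\bar R+R_{\rm mol}+R'),\qquad R'=\mathcal O(1/\lambda).$$
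Define
$$R_+=R-\bar R-R_{\rm mol}-R' .$$
Then $\mathcal E(\Psi_+)+\mathcal DR_+=\mathcal E(\Psi)+\mathcal DR$. All the terms are supported in $\Sigma_+\times K_+$, which proves (S1).

By (13), (14) and (21), we have $|\nabla^kR_+|\le C\lambda^{k-1}$ for $k\le2$, and $|\bar DR_+|\le C$. The new material derivative is $D_+=\bar D+\nabla^\perp(\Psi'+\psi)\cdot\nabla$, and $|\nabla(\Psi'+\psi)|\le C$. Using also (S2), we obtain for $k\le2$
$$|\nabla^kR_+|\le Cn^{k-1},\qquad|D_+R_+|\le C,\qquad|\nabla^{k+2}\Psi_+|\le Cn^{k+1},\qquad|D_+\nabla^2\Psi_+|\le Cn^2 .$$
The new parameters satisfy $\delta_+=\Gamma/n$ and $\ell_+\le\tau_+=1/(\Gamma n)$. So (S2) and (S3) hold at the new level for all $\Gamma\ge N_0$, if $N_0$ is large.

### 5.7. The new energy gap

Integrating by parts,
$$h_+-h=\langle|\nabla\psi|^2\rangle-2\langle\psi\Delta\Psi\rangle .$$
By (21) and (S2), both integrands have bounded $\bar D$-derivative. Thus $|h_+'|\le C\le\Gamma^2=\delta_+/\tau_+$.

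The term $\langle\psi\Delta\Psi\rangle$ is $O(1/\lambda)$. By disjointness of the waves and (16),
$$\langle\nabla\psi_1\cdot\nabla\psi_2\rangle=-\langle\psi_2\Delta\phi\rangle=\lambda^{-2}\sum_{\mathcal I_2}\big\langle W_I\{\zeta_I,\Delta\phi\}\big\rangle=O(1/\lambda),$$
because $\nabla_h\Delta\phi=O(\lambda)$. Now (18) and (20) give
$$g_+=y-E_0r_0^2+O(1/n).$$

Suppose $t\in\Sigma_+$. Then $t$ lies within $1/\lambda$ of a time where $y\ge d$, so $y(t)\ge d-C/n$. If $y(t)>d$ we use (19), and otherwise $r_0(t)=0$. In both cases
$$d-C/n\le g_+(t)\le2d+C/n .$$
Since $d=2M\delta_+$, this gives $M\delta_+\le g_+(t)\le5M\delta_+$ for large $N_0$.

Suppose $t\notin\Sigma_+$. Then $\psi(t)=0$, $E_1(t)=0$ and $y(t)\le d$. Hence
$$0\le g_+(t)=g(t)\le d+1/n\le5M\delta_+ .$$
This proves (S4).

### 5.8. Properties (i) and (ii)

At time $t$, the construction uses only indices with $|t-j|\le4$. It tests whether $j\in\Sigma^2$, follows trajectories for times at most $4$, and mollifies in time at scales at most $1$. Inspection of the formulas shows that no data outside $[t-10,t+10]$ enter. This proves (i).

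For (ii), reverse the sign of $a_I$ for all $I\in\mathcal I_2$ with $|j-t_*|<1$. No estimate depends on these signs, and the output changes only where $|t-t_*|<2$. At time $t_*$ the two stream functions differ by $2\psi_2$. Since $r(t_*)\ge1$ and $|r^{-2}S|\le1/4$, Lemma 7 gives
$$\langle|\nabla\psi_2|^2\rangle(t_*)\ge\big\langle\eta^2\operatorname{tr}(r^2\mathrm{Id}+S)\big\rangle-\frac C\lambda\ge\frac12-\frac C\lambda\ge\frac14$$
for large $N_0$. This proves (ii). Taking $N_0>16C_0^2$ large enough for all the requirements above completes the proof of Lemma 4. ∎

## References

[BMT] D. W. Boutros, S. Markfelder, E. S. Titi, *A generalized framework for $L^r$ convex integration and its application to geophysical models*, arXiv:2606.12192.

[BV] T. Buckmaster, V. Vicol, *Nonuniqueness of weak solutions to the Navier–Stokes equation*, Ann. of Math. 189 (2019).

[CET] P. Constantin, W. E, E. S. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).

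[DLY] L. Du, X. Li, W. Ye, *Dissipative solutions for 2D Onsager's conjecture*, arXiv:2506.15396.

[DS] S. Daneri, L. Székelyhidi Jr., *Non-uniqueness and h-principle for Hölder-continuous weak solutions of the Euler equations*, Arch. Ration. Mech. Anal. 224 (2017).

[DT] L. De Rosa, R. Tione, *Sharp energy regularity and typicality results for Hölder solutions of incompressible Euler equations*, arXiv:1908.03529.

[GR] V. Giri, R.-O. Radu, *The Onsager conjecture in 2D: a Newton–Nash iteration*, Invent. Math. 238 (2024).

[GS] M. Giardi, L. Székelyhidi Jr., *Onsager's conjecture for ideal magnetohydrodynamics*, arXiv:2609.19506.

[I1] P. Isett, *Hölder continuous Euler flows in three dimensions with compact support in time*, Ann. of Math. Studies 196 (2017).

[I2] P. Isett, *Regularity in time along the coarse scale flow for the incompressible Euler equations*, Trans. Amer. Math. Soc. 376 (2023).

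[I3] P. Isett, *On the endpoint regularity in Onsager's conjecture*, arXiv:1706.01549.

[IO] P. Isett, S.-J. Oh, *On the kinetic energy profile of Hölder continuous incompressible Euler flows*, Ann. Inst. H. Poincaré C 34 (2017); see also arXiv:1402.2305.

[N1] M. Novack, *On the weak solutions to the 3D inviscid quasi-geostrophic system*, arXiv:1709.10495.

[N2] M. Novack, *Non-uniqueness of weak solutions to the 3D quasi-geostrophic equations*, arXiv:1812.08734.

[PV] M. Puel, A. Vasseur, *Global weak solutions to the inviscid 3D quasi-geostrophic equation*, Comm. Math. Phys. 339 (2015).
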